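\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ve}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\avg}{avg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{On the optimal smoothness and the singular set\\ of H\"older-doubling measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the support of a measure that doubles like $n$-dimensional Lebesgue measure, up to an error of order $r^\alpha$ at scale $r$. Preiss, Tolsa and Toro \cite{PTT} showed that the support is a $C^{1,\beta}$ manifold outside a null set, for some $\beta>0$. We find the best $\beta$ for every $\alpha$, and we sharpen the description of the singular set. For the latter purpose we classify the $3$-uniform measures in every codimension.

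We first fix the terminology. Let $0<n<m$ be integers. For a closed set $\Sigma\subset\RR^m$, $x\in\Sigma$ and $B=B(x,r)$, put
\[
\theta(x,r)=\frac1r\inf_L d_H(\Sigma\cap B,L\cap B),\qquad
\beta(x,r)=\frac1r\inf_L\sup_{y\in\Sigma\cap B}\dist(y,L).
\]
Here $L$ runs over the $n$-planes containing $x$, and $d_H$ is the Hausdorff distance. The point $x$ is \emph{regular} if $\theta(x,r)\to0$ as $r\to0$. The other points form the \emph{singular set} $\cS$.

\begin{defn}
A Radon measure $\mu$ with support $\Sigma$ is \emph{$\alpha$-doubling} if to every compact $K\subset\Sigma$ there corresponds $C_K$ with
\begin{equation}\label{hyp}
\left|\frac{\mu(B(x,tr))}{\mu(B(x,r))}-t^n\right|\le C_Kr^\alpha
\qquad(x\in K,\ 0<r\le1,\ \tfrac12\le t\le1).
\end{equation}
\end{defn}

\begin{defn}
A nonzero measure $\nu$ is \emph{$n$-uniform} if $\nu(B(x,r))=\omega_nr^n$ for all $x\in\supp\nu$ and $r>0$, where $\omega_n$ is the volume of the unit ball of $\RR^n$. It is \emph{flat} if its support is an $n$-plane. It is \emph{conical} if $\nu(rA)=r^n\nu(A)$ for all $r>0$ and all Borel sets $A$.
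\end{defn}

Our starting point is the following theorem. It extends work of David, Kenig and Toro \cite{DKT} on flat sets of codimension one.

\begin{thm}[\cite{PTT}]\label{ptt}
For every $\alpha>0$ there is $\beta>0$ such that the support of an $\alpha$-doubling measure is a $C^{1,\beta}$ submanifold of dimension $n$ outside $\cS$. The set $\cS$ is closed and $\HH^n$-null, and it is empty if $n\le2$.
\end{thm}

For $n\ge3$ singular points do occur, because $\HH^n$ restricted to the cone
\begin{equation}\label{kp}
\{x\in\RR^{n+1}: x_4^2=x_1^2+x_2^2+x_3^2\}
\end{equation}
is $n$-uniform \cite{KoP}. Nimer \cite{N1,N3} proved that $\cS$ always has Hausdorff dimension at most $n-3$. For $m=n+1$, Badger and Lewis \cite{BL} obtained this bound for the Minkowski dimension. For $n=3$, $m=4$, Lewis \cite{Le} showed that near a singular point $\Sigma$ is a $C^{1,\beta}$ image of \eqref{kp}. Tejeda \cite{Te} treats anisotropic versions of \eqref{hyp} in codimension one. We know of no earlier determination of the best $\beta$.

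Let $C_*^s$ denote the H\"older--Zygmund class. It equals $C^{k,s-k}$ when $k<s<k+1$ with $k$ an integer. Our first two results improve the two halves of Theorem \ref{ptt}.

\begin{thm}\label{A}
Let $\alpha>0$, and let $\mu$ be $\alpha$-doubling with support $\Sigma\subset\RR^m$. Then $\Sigma\setminus\cS$ is an $n$-dimensional submanifold of class $C_*^{1+\alpha/2}$. In particular it is of class $C^{1,\beta}$ for
\[
\beta=\alpha/2\ \text{ if }\alpha<2,\qquad\text{every }\beta<1\ \text{ if }\alpha=2,\qquad\beta=1\ \text{ if }\alpha>2.
\]
For $\alpha\le2$ no larger $\beta$ is possible, whatever $n$ and $m$ are.
\end{thm}

\begin{thm}\label{B}
Let $\mu$ be as in Theorem \ref{A}, with $n\ge3$.
\begin{itemize}
\item[(a)] Bounded subsets of $\cS$ have upper Minkowski dimension at most $n-3$.
\item[(b)] If $n=3$, then $\cS$ is locally finite, in every codimension.
\item[(c)] If $m=n+1$, then $\cS$ is locally contained in an $(n-3)$-dimensional $C^{1,\gamma}$ submanifold, with $\gamma=\gamma(\alpha)>0$.
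\end{itemize}
\end{thm}

Part (b) comes from the next theorem. For $\xi_1,\dots,\xi_N\in\RR^{m-3}$ put
\[
C_\xi=\{(v,|v|\xi_i):v\in\RR^3,\ 1\le i\le N\}.
\]

\begin{thm}\label{C}
Up to an isometry, every $3$-uniform measure on $\RR^m$ equals $\HH^3\res C_\xi$, where
\begin{equation}\label{latin}
\{\xi_i\cdot\xi_j:1\le j\le N\}=\{N-1,N-3,\dots,1-N\}\qquad\text{for each }i.
\end{equation}
\end{thm}

The case $N=1$ is the plane, and $N=2$ is \eqref{kp}. The other cones were found by Nimer \cite{N2}, who proved that they are uniform and that they include all \emph{conical} $3$-uniform measures when $m=5$. Theorem \ref{C} removes both restrictions.

Two questions remain open here. We do not prove that $\HH^{n-3}\res\cS$ is locally finite when $n\ge4$ and $m\ge n+2$. Nor do we claim that the order $1+\alpha/2$ is optimal when $\alpha>2$.

Theorem \ref{A} is proved by blow-up, in the manner of Simon \cite{Si}. We test \eqref{hyp} against radial kernels whose Fourier transform vanishes near the origin. After averaging, the density and all terms linear in the graph drop out, and the remaining quadratic identity obeys a Liouville theorem. For Theorem \ref{C} we expand the support at infinity, using the Gaussian moments of Preiss \cite{Pr}.

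\section{Preliminaries}

We collect here the known results on which the proofs depend.

\begin{prop}[\cite{DKT}; {\cite[Proposition 2.1]{PTT}}]\label{dens}
Let $\mu$ be $\alpha$-doubling, $\mu_0=\HH^n\res\Sigma$ and $\alpha_0=\alpha/(1+\alpha)$. The density $D(x)=\lim_{r\to0}\mu(B(x,r))/\omega_nr^n$ is positive and locally $C^{\alpha_0}$ on $\Sigma$, and $\mu=D\mu_0$. Moreover $\mu_0(B(x,r))=\omega_nr^n(1+O(r^{\alpha_0}))$, locally uniformly on $\Sigma$.
\end{prop}

Applying \eqref{hyp} at the radii $2^{-k}r$ and summing the errors, we also get
\begin{equation}\label{ball}
\mu(B(x,r))=D(x)\omega_nr^n+O(r^{n+\alpha})\quad\text{locally uniformly on }\Sigma.
\end{equation}
Conversely, \eqref{ball} with $D$ positive and continuous implies \eqref{hyp}.

Write $\nu_{x,r}(A)=r^{-n}\nu(x+rA)$. Fix $\varphi\in C_c(\RR^m)$ with $\varphi\ge\chi_{B(0,1)}$. Let $\Phi(\nu)$ be the minimum of $\int\varphi(y)\dist(y,L)^2d\nu$ over linear $n$-planes $L$. This functional is weakly continuous. For a polynomial $P$, set
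\[
\langle P\rangle_t=(2\pi t)^{-n/2}\int P(y)e^{-|y|^2/2t}\,d\nu(y).
\]

\begin{thm}[\cite{Pr}; see also \cite{DeL}]\label{preiss}
Let $\nu$ be $n$-uniform. Then $\nu=\HH^n\res\supp\nu$, and $\nu$ is flat if $n\le2$. Moreover:
\begin{itemize}
\item[(i)] As $R\to\infty$, $\nu_{0,R}$ tends to a conical uniform measure $\nu_\infty$. There is $\ve_0=\ve_0(n,m)>0$ such that $\nu$ is flat if $\Phi(\nu_\infty)\le\ve_0$.
\item[(ii)] As $t\to\infty$, $\langle P\rangle_t$ has a full asymptotic expansion in integer powers $t^i$, $i\le\frac12\deg P$.
\item[(iii)] For every integer $q\ge1$, $\supp\nu$ lies in the zero set of a polynomial $p_q$ of degree at most $2q$ whose part of degree $2q$ is
\[
p_q^*(x)=\frac{2^qq!}{(2q)!}(2\pi)^{-n/2}\int(x\cdot y)^{2q}e^{-|y|^2/2}d\nu_\infty(y)-|x|^{2q}.
\]
\end{itemize}
\end{thm}

Parts (ii) and (iii) are \cite[Theorem 3.6]{Pr}, where $0\in\supp\nu$. They hold for any choice of origin. For (ii) this follows by expanding $e^{a\cdot y/t}$ in its Taylor series, and (iii) is invariant under translation.

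\begin{thm}\label{known}
Let $\nu$ be $n$-uniform, $n\ge3$.
\begin{itemize}
\item[(i)] {\rm\cite{KoP}} If $m=n+1$, then $\supp\nu$ is a plane or is congruent to \eqref{kp}.
\item[(ii)] {\rm\cite{N1}} The singular set of $\nu$ has Hausdorff dimension at most $n-3$.
\item[(iii)] {\rm\cite{N1,N2}} If $n=3$ and $\nu$ is conical, then $\Omega=\supp\nu\cap S^{m-1}$ is a finite disjoint union of round $2$-spheres, and $\HH^2(\Omega\cap B(x,r))=\pi r^2$ for $x\in\Omega$, $r\le2$.
\end{itemize}
\end{thm}

The next two facts about Reifenberg flat sets are standard. See \cite[Section 8]{DKT} for the degree argument behind (i), and \cite[Proposition 9.1]{DKT} with its proof for (ii).

\begin{lem}\label{reif}
There is $\delta_0(n,m)>0$ as follows. Let $\Gamma\ni0$ be closed, with $\theta(x,r)\le\delta_0$ for $x\in\Gamma\cap B(0,1)$ and $r\le1$.
\begin{itemize}
\item[(i)] If $R\le\delta_0$ and $\Gamma\cap B(0,2R)$ lies within $\delta_0R$ of $\RR^n\times\{0\}$, then its projection on $\RR^n$ contains $\{|z|\le R\}$.
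\item[(ii)] If $0<\gamma<1$ and $\beta(x,r)\le r^\gamma$ for the same $x$ and $r$, then near $0$ the set $\Gamma$ is a $C^{1,\gamma}$ graph over its tangent plane. The size of the neighborhood and the bound on the norm depend only on $n,m,\gamma$.
\end{itemize}
\end{lem}

Call a sequence $\nu_j$ \emph{admissible} if it consists of uniform measures with supports meeting a fixed ball, or if $\nu_j=(\mu_0)_{x_j,r_j}$ with $x_j\in\Sigma$ bounded and $r_j\to0$. In both cases a subsequence converges weakly to a uniform measure, and the supports converge locally in Hausdorff distance. The following lemma is a variant of \cite[Section 4]{PTT} and of results in \cite{N1,N3}.

\begin{lem}\label{persist}
Let $\nu_j\to\nu$ be admissible, and let $x_j\in\supp\nu_j$ tend to a regular point $x$ of $\nu$. If $r_j\to0$, then every limit of $(\nu_j)_{x_j,r_j}$ is flat. Moreover $x_j$ is regular for $\nu_j$ when $j$ is large.
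\end{lem}

\begin{proof}
If either claim fails, Theorem \ref{preiss}(i) gives a subsequence and radii $r_j'\to0$ with $\Phi((\nu_j)_{x_j,r_j'})>\ve_0$. Fix $\rho$ such that $\Phi(\nu_{x,r})<\ve_0/2$ for $r\le\rho$. Let $\rho_j$ be the largest radius in $[r_j',\rho]$ with $\Phi((\nu_j)_{x_j,\rho_j})=\ve_0$. Then $\rho_j\to0$. A limit $\lambda$ of $(\nu_j)_{x_j,\rho_j}$ is uniform and has $\Phi(\lambda_{0,R})\le\ve_0$ for all $R\ge1$. So $\lambda$ is flat, although $\Phi(\lambda)=\ve_0$.
\end{proof}

Apply this to blow-ups of $\mu_0$ at a regular point $x$, at radii tending to $0$ slowly. It shows that $\cS$ is closed and that $\theta(y,r)\to0$ as $(y,r)\to(x,0)$.

\section{Control on the smoothness of $\Sigma$}

Let $\cK$ be the class of real radial functions $\kappa$ on $\RR^n$ such that $\hat\kappa\in C_c^\infty$ and $\hat\kappa$ is constant near $0$. Let $\cK_0$ be the subclass for which the constant is zero. For $\kappa\in\cK$ write $\kappa(z)=F'(|z|^2)$, where $F$ is smooth on $[0,\infty)$ and decreases rapidly with all its derivatives. Put $F_i(z)=F^{(i)}(|z|^2)$. From $\nabla F_i=2zF_{i+1}$ we get
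\begin{equation}\label{ladder}
\xi\,\widehat{F_i}(\xi)=2\nabla\widehat{F_{i+1}}(\xi).
\end{equation}
Thus $\widehat{F_0}$ has compact support and vanishes near $0$. If $\kappa\in\cK_0$ and $i\ge2$, induction shows that $\widehat{F_i}$ is a polynomial of degree at most $2i-4$ near $0$. Hence, for $\kappa\in\cK_0$, $i\ge0$ and multi-indices $b$,
\begin{equation}\label{hole}
\widehat{z^bF_i}=0\ \text{ on a fixed ball about }0\quad\text{if }|b|\ge2i-1.
\end{equation}

Since $\int F_0=0$, the leading term of \eqref{ball} cancels when we integrate in the radius. So \eqref{ball} bounds the integral of $F(|x-y|^2/r^2)$ near $x$ by $Cr^{n+\alpha}$. We combine this with a Liouville theorem.

\begin{lem}\label{liou}
Let $\psi:\RR^n\to\RR^k$ be measurable and bounded by a polynomial. Suppose that for every $\kappa\in\cK_0$ the Fourier transform of $\psi\cdot(\kappa*\psi)$ vanishes near $0$. Then $\psi$ is a polynomial.
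\end{lem}

\begin{proof}
For a large integer $\sigma$ we have
\begin{equation}\label{growth}
\int_{B(0,R)}|\kappa*\psi|^2\le C_\kappa R^\sigma\qquad\text{for all }\kappa\in\cK_0,\ R\ge1.
\end{equation}
We show that if $\sigma\ge0$, then $\sigma$ can be lowered by one. Fix a Schwartz function $\chi\ge\chi_{B(0,1)}$ with $\hat\chi$ compactly supported, and put $\chi_R=\chi(\cdot/R)$. Given $\kappa$, choose $\kappa'\in\cK_0$ with $\widehat{\kappa'}=1$ near $\supp\hat\kappa$. Set $u=\kappa'*\psi$ and $g=\kappa*\psi=\kappa*u$.

For large $R$, the spectrum of $\chi_R\,(\kappa*g)$ lies where $\widehat{\kappa'}=1$. The hypothesis for $\kappa*\kappa$ therefore gives
\[
0=\int\chi_R\,\psi\cdot(\kappa*g)=\int\chi_R\,u\cdot(\kappa*g).
\]
Consequently
\[
\int\chi_R|g|^2=\iint(\chi_R(x)-\chi_R(y))\,\kappa(x-y)\,u(y)\cdot g(x)\,dx\,dy.
\]
For every $M$, the kernel on the right is at most
\[
C_MR^{-1}(1+|x|/R)^{-M}(1+|y|/R)^{-M}(1+|x-y|)^{-M}.
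\]
By Cauchy--Schwarz and \eqref{growth} for $u$ and $g$, the integral is $O(R^{\sigma-1})$.

Repeating, we reach $\sigma=-1$. Then $\kappa*\psi=0$ for all $\kappa\in\cK_0$, so $\hat\psi$ is supported at the origin.
\end{proof}

The first application is a power decay of $\beta(x,r)$. Such a decay is the subject of \cite[Section 3]{PTT}. We give an independent proof, since we shall need uniform constants.

\begin{prop}\label{first}
For $0<\gamma\le\frac12$ there is $\delta\in(0,\delta_0)$ as follows. Let $\lambda$ be a measure with support $\Gamma$. Assume that
\[
\left|\frac{\lambda(B(x,r))}{\omega_nr^n}-1\right|\le\delta^2r^{2\gamma},\qquad\theta(x,r)\le\delta\qquad(x\in\Gamma\cap B(0,2),\ r\le1).
\]
Then $\beta(x,r)\le r^\gamma$ for $x\in\Gamma\cap B(0,1)$ and $r\le1$.
\end{prop}

\begin{proof}
Take counterexamples with $\delta=\delta_j\to0$, and move the bad point to the origin. Choose $r$ with $\ve:=\beta(0,r)>r^\gamma$ and $\beta(0,\rho)\le\rho^\gamma$ for $2r\le\rho\le1$. Then $r\le r^{2\gamma}<\ve^2\le\delta^2$.

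Dilate by $1/r$, and let $\RR^n\times\{0\}$ be a best plane for $\beta(0,1)$. Now $\beta(0,R)\le\ve R^{1/2}$ for $2\le R\le\ve^{-2}$, and the error in the density ratio at radius $R\le\ve^{-2}$ is at most $\delta^2\ve^2R^{2\gamma}$. As $\theta\le\delta$, best planes at radii $R$ and $2R$ make an angle $O(\ve R^{1/2})$. So every point $(z,\ve\zeta)$ of $\Gamma\cap B(0,4/\ve)$ satisfies
\begin{equation}\label{height}
|\zeta|\le C(1+|z|)^{3/2}.
\end{equation}

Let $\tilde\Gamma_j$ be the set of these $(z,\zeta)$, and let $\tilde\lambda_j$ be the corresponding image of $\lambda\res B(0,4/\ve)$. Along a subsequence they converge to a closed set $\tilde\Gamma\ni0$ and to a measure $\tilde\lambda$ on $\tilde\Gamma$ that projects to Lebesgue measure. Let $\psi(z)$ and $\Psi(z)$ be the conditional means of $\zeta$ and $|\zeta|^2$ under $\tilde\lambda$.

For $\kappa\in\cK$ put $\Lambda_j(z)=-\ve^{-2}\int F_0(z-y)\,d\tilde\lambda_j(y,\zeta')$. If $(z,\zeta)\in\tilde\Gamma_j$ and $|z|\le1/\ve$, the density estimate gives
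\[
\int F(|z-y|^2+\ve^2|\zeta-\zeta'|^2)\,d\tilde\lambda_j=o(\ve^2).
\]
By Taylor's formula,
\[
\Lambda_j(z)=\int\kappa(z-y)|\zeta-\zeta'|^2\,d\tilde\lambda_j+o(1)(1+|z|)^6.
\]
By Lemma \ref{reif}(i) this applies to every $z$ with $|z|\le1/\ve$. For other $z$ we have $|\Lambda_j(z)|\le C\ve^{-n-2}\le C|z|^{n+2}$. So the $\Lambda_j$ are bounded by one polynomial, and their spectra lie in a fixed annulus. A subsequence converges locally uniformly to a function $\Lambda$ with $\hat\Lambda=0$ near $0$, and
\begin{equation}\label{Lam}
\Lambda(z)=\hat\kappa(0)|\zeta|^2-2\zeta\cdot(\kappa*\psi)(z)+(\kappa*\Psi)(z)\qquad\text{on }\tilde\Gamma.
\end{equation}

Average \eqref{Lam} in $\zeta$, for $\kappa\in\cK_0$. Lemma \ref{liou} shows that $\psi$ is a polynomial, and by \eqref{height} it is affine.

Next take $\hat\kappa=1$ near $0$, and put $V=\Psi-|\psi|^2\ge0$. Convolution with $\kappa$ preserves polynomials, so \eqref{Lam} reads $\Lambda=|\zeta-\psi|^2+\kappa*V$. Averaging in $\zeta$ gives $\Lambda=V+\kappa*V$. Testing with $\chi_R$ for large $R$, we find $\int\chi_RV=0$. Hence $V=0$ and $\Lambda=0$, and $\tilde\Gamma$ lies in the graph of $\psi$. This graph is a plane through $0$, so $\beta(0,1)=o(\ve)$, a contradiction.
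\end{proof}

We now raise the exponent. Put $s=1+\alpha/2$ and fix an integer $d\ge s$. Let $\osc(f;x,r)$ be the distance in $L^\infty(B(x,r))$ from $f$ to the polynomials of degree at most $d$. Recall that for $0<\sigma\le d$, a bound $\osc(f;x,r)\le Cr^\sigma$ characterizes $C^\sigma_*$ locally.

\begin{prop}\label{second}
Given $0<\gamma<\min(1,\alpha/2)$ and $M\ge1$, there are $\varrho,C>0$ as follows. Let $\phi:\RR^n\to\RR^{m-n}$ and $w:\RR^n\to\RR$ satisfy $\|\phi\|_{C^{1,\gamma}}+\|w\|_{C^\gamma}\le M$, $\nabla\phi(0)=0$ and $w(0)\ge1/M$. Suppose that for $|x|\le1/M$ there is a number $c(x)$ with
\[
\Big|\int_{|x-y|^2+|\phi(x)-\phi(y)|^2<\rho^2}w(y)\,dy-c(x)\rho^n\Big|\le M\rho^{n+\alpha}\qquad\text{for all }\rho>0.
\]
Then $\osc(\phi;x,r)\le Cr^s$ for $|x|\le\varrho$ and $r>0$.
\end{prop}

\begin{proof}
Suppose that $(\phi_j,w_j)$ violates the conclusion with $\varrho=1/j$ and $C=j$. Put
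\begin{gather*}
W_j(x,r)=r^s+\big(\delta_j+\dist(x,B(0,1/j))^s\big)r^{1+\gamma},\\
\Theta_j=\sup_{x,r}\frac{\osc(\phi_j;x,r)+r\osc(w_j;x,r)}{W_j(x,r)},
\end{gather*}
with $\delta_j>0$ so small that $\Theta_j>j$. The numerator is at most $Cr^{1+\gamma}$, so $\Theta_j$ is finite. Choose $(x_j,r_j)$ where the quotient exceeds $\Theta_j/2$. The same bound forces $x_j\to0$ and $r=r_j\to0$. The number $\ve=\Theta_jW_j(x_j,r)/r$ satisfies
\begin{equation}\label{eps}
\ve\le Cr^\gamma,\qquad r^\alpha=o(\ve^2).
\end{equation}

Write
\[
r^{-1}\big(\phi_j(x_j+rz)-\phi_j(x_j)\big)=P(z)+\ve\psi_j(z),\qquad w_j(x_j+rz)=T(z)+\ve g_j(z),
\]
where $P$ and $T$ are best polynomial approximations on $B(0,1)$. Let $L=\nabla\phi_j(x_j)$, so that $L\to0$. The coefficients of $P-Lz$ and of $T-w_j(x_j)$ are $O(r^\gamma)$. The definition of $\Theta_j$ gives
\begin{gather}
\osc(\psi_j;z,\rho)+\rho\osc(g_j;z,\rho)\le C(1+|z|)^s(\rho^s+\rho^{1+\gamma}),\label{up}\\
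\tfrac12\le\osc(\psi_j;0,1)+\osc(g_j;0,1)\le1.\label{low}
\end{gather}
Comparing best polynomials on dyadic balls, we see that $\psi_j$ and $g_j$ are bounded by $C(1+|z|)^{d+1}$ and are locally equicontinuous. Let $\psi$ and $g$ be subsequential limits. We will show that both are polynomials. By \eqref{up} their degrees are then at most $d$, and this contradicts \eqref{low}.

Fix $\kappa\in\cK_0$, and write $[f]=f(z)-f(y)$. Then
\begin{equation}\label{I}
I(z):=\int F\big(|z-y|^2+|[P]+\ve[\psi_j]|^2\big)(T+\ve g_j)(y)\,dy=O\big(r^\alpha(1+|z|)^\alpha\big).
\end{equation}
This follows from the hypothesis when $|x_j+rz|\le1/M$, and from $|I|\le C$ otherwise. The argument of $F$ is $Q+h_0+\ve h_1+\ve^2h_2$, where
\begin{gather*}
Q=|z-y|^2+|L(z-y)|^2,\qquad h_0=|[P]|^2-|L(z-y)|^2,\\
h_1=2[P]\cdot[\psi_j],\qquad h_2=|[\psi_j]|^2.
\end{gather*}
It differs from $Q$ by at most $Cr^\gamma(1+|z|+|y|)^C$, and both numbers are at least $|z-y|^2$. Expand $F$ about $Q$ to a fixed order $J\ge2$ with $J\gamma\ge\alpha$. By \eqref{eps} and \eqref{I},
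\begin{equation}\label{exp}
I_0+\ve I_1+\ve^2I_2=o(\ve^2)(1+|z|)^C,
\end{equation}
where $I_k(z)$ is the coefficient of $\ve^k$ in
\[
\sum_{i\le J}\frac1{i!}\int F^{(i)}(Q)(h_0+\ve h_1+\ve^2h_2)^i(T+\ve g_j)(y)\,dy.
\]

The polynomials $h_0^i$ and $h_0^{i-1}[P]$ vanish to order at least $2i-1$ on $\{z=y\}$. Let $G(z,y)$ be $F^{(i)}(Q)$ times one of them. By \eqref{hole} and a linear change of variables close to the identity,
\[
\int G(z,y)p(y)\,dy=0,\qquad\int\chi(z)G(z,y)\,dz=0.
\]
Here $p$ is any polynomial, and $\chi$ is any Schwartz function with spectrum in a small ball about $0$ that depends only on $\kappa$.

The first identity shows that $I_0=0$, and that the terms of $I_1$ containing $\psi_j(z)$ vanish. The other terms of $I_1$ contain $\psi_j(y)$ or $g_j(y)$, and the second identity gives $\int\chi I_1=0$. Since the coefficients of $h_0$, $[P]$ and $T-w_j(x_j)$ tend to zero, we also have
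\begin{align*}
I_1&=F_0*g_j+o(1)(1+|z|)^C,\\
I_2&=w_j(x_j)\int\kappa(z-y)|[\psi_j]|^2\,dy+o(1)(1+|z|)^C.
\end{align*}

Dividing \eqref{exp} by $\ve$ gives $F_0*g=0$. By \eqref{ladder}, $\kappa$ can be chosen so that $\widehat{F_0}\ne0$ at any given $\xi\ne0$. Hence $g$ is a polynomial.

Integrating \eqref{exp} against $\chi$ and dividing by $\ve^2$ gives
\[
0=\iint\chi(z)\kappa(z-y)|\psi(z)-\psi(y)|^2\,dy\,dz=-2\int\chi\,\psi\cdot(\kappa*\psi).
\]
By Lemma \ref{liou}, $\psi$ is a polynomial as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $x$ be regular and $\gamma=\alpha_0/2$. By Proposition \ref{dens} and Lemma \ref{persist}, Proposition \ref{first} applies to $(\mu_0)_{x,\rho}$ for small $\rho$. By Lemma \ref{reif}(ii), near $x$ the set $\Sigma$ is the graph of a $C^{1,\gamma}$ map $\phi$. Let $w\in C^\gamma$ be $D$ times the area element, and cut off $\phi$ and $w$ outside a small ball. By \eqref{ball}, Proposition \ref{second} applies, and $\phi\in C_*^{1+\alpha/2}$ near $x$.

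We turn to sharpness. Let $\alpha<2$, and let $\Sigma$ be any closed $C^{1,\alpha/2}$ submanifold. Over the tangent plane at $x$, the set $\Sigma\cap B(x,r)$ is a graph with area element $1+O(r^\alpha)$. Its domain lies between the balls of radii $r(1-Cr^\alpha)$ and $r$. So $\HH^n\res\Sigma$ satisfies \eqref{ball}. The graph of $|z|^{1+\alpha/2}$ shows that $\beta$ cannot exceed $\alpha/2$.

For $\alpha=2$, take a simple closed plane curve with arclength $t$, smooth for $t\ne0$, whose curvature near $t=0$ is $k(t)=|\log|t||^{1/2}$. It is not $C^{1,1}$. Give it a positive density $D$, smooth for $t\ne0$, with $D(0)=1$, $D'(0)=0$ and $D''=-k^2/4$ near $0$. For small $t$ and $r$, let $k_0=k(|t|+r)$. Then
\[
\int_{t-2r}^{t+2r}|k^2-k_0^2|\le Cr,\qquad\text{and so}\qquad\int_{t-2r}^{t+2r}|k-k_0|\le Cr/k_0.
\]
Comparison with a circle of curvature $k_0$ shows that both arcs from the point $t$ to the boundary of the ball of radius $r$ have length $r+k_0^2r^3/24+O(r^3)$. On these arcs $(D-1)k_0^2=O(1)$. Also
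\[
\int_{t-r}^{t+r}D=2rD(t)-k_0^2r^3/12+O(r^3).
\]
The terms in $k_0^2$ cancel, so \eqref{ball} holds with $\alpha=2$. Taking the product with $\RR^{n-1}$ preserves \eqref{ball} and gives an example for all $n$ and $m$.
\end{proof}

For uniform measures the same argument applies with every $\alpha$, and all constants are uniform. With Lemma \ref{persist} this yields the following.

\begin{cor}\label{smooth}
If uniform measures $\nu_j$ converge to $\nu$, then near each regular point of $\nu$ their supports are eventually single graphs, which converge in $C^\infty$.
\end{cor}

\section{On the size of the singular set}

We now deduce Theorem \ref{B}. Part (b) uses Theorem \ref{C}, whose proof occupies the last section.

\begin{proof}[Proof of Theorem \ref{B}(a)]
Fix $\sigma>n-3$ and a compact set $K\subset\cS$. We claim that there are $r_0,c>0$ such that, for $x\in K$ and $r\le r_0$, the set $K\cap\overline B(x,r)$ is covered by balls centered in $K$ with radii $\rho_i\ge cr$ and $\sum\rho_i^\sigma\le r^\sigma/2$.

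Otherwise take counterexamples with $r_j,c_j\to0$ and $(\mu_0)_{x_j,r_j}\to\nu$. By Theorem \ref{known}(ii), finitely many open balls with $\sum(2\rho_i)^\sigma\le1/2$ cover the singular set of $\nu$ in $\overline B(0,1)$. By Lemma \ref{persist} they cover $r_j^{-1}(K-x_j)\cap\overline B(0,1)$ for large $j$. Recentering them and doubling the radii gives a contradiction.

Now cover $K$ by balls of radius $r_0$, and apply the claim repeatedly to each ball of radius greater than $\rho$. The final radii lie in $[c\rho,\rho]$, and the sum of their $\sigma$-th powers is bounded. So there are at most $C\rho^{-\sigma}$ balls.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(b)]
Suppose that $x_j\in\cS\setminus\{x\}$ tend to $x\in\cS$. By Lemma \ref{persist}, a limit of $(\mu_0)_{x,|x_j-x|}$ is singular at $0$ and at a unit vector. By Theorem \ref{C} it has at most one singular point.
\end{proof}

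\begin{proof}[Proof of Theorem \ref{B}(c)]
We use approximate quadratic equations for $\Sigma$, an idea found in \cite{KoP,DKT,Le}. Work near $x_0\in\cS$, and put
\[
G_r(x)=(2\pi r^2)^{-n/2}\int_{B(x_0,1)}e^{-|x-y|^2/2r^2}d\mu_0(y).
\]
Then $|\nabla^3G_r|\le Cr^{-3}$. On $\Sigma$ we have $G_r=1+O(r^{\alpha_0})$ and $r^2\Delta G_r=-1+O(r^{\alpha_0})$.

For $x\in\cS$ and small $\rho$, the set $\Sigma_{x,\rho}=\rho^{-1}(\Sigma-x)\cap B(0,1)$ is uniformly close to a rotation of \eqref{kp}. This follows from Lemma \ref{persist} and Theorem \ref{known}(i). A polynomial of degree at most $2$ that vanishes on this cone is a multiple of its defining form, which is not harmonic. Hence
\begin{equation}\label{norm}
\|p\|\le C\Big(\sup_{\Sigma_{x,\rho}}|p|+|\Delta p|\Big)\qquad\text{if }\deg p\le2.
\end{equation}

Let $\ve=r^{\alpha_0/3}$, $\rho=\ve r$ and $t\in[r/2,r]$. By Taylor's formula,
\[
p_t(y)=t^2\big(\rho^{-1}\nabla G_t(x)\cdot y+\tfrac12\nabla^2G_t(x)(y,y)\big)
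\]
is $O(\ve)$ on $\Sigma_{x,\rho}$. Apply \eqref{norm} to $p_r$ and to $p_r-p_t$, and sum over dyadic scales. We obtain a symmetric matrix $B_x$ of trace $-1$ with
\[
r^2|\nabla G_r(x)|\le C\ve r,\qquad r^2\nabla^2G_r(x)=B_x+O(\ve).
\]
A limit of $p_r$ vanishes on a rotation of \eqref{kp}. So $B_x$ has rank $4$, and its eigenvalues do not depend on $x$.

Given a nearby $x'\in\cS$, choose $r$ with $|x-x'|=r^{1+\alpha_0/6}$. Taylor's formula for $\nabla^2G_r$ and $\nabla G_r$ gives, with $\gamma=\alpha_0/(6+\alpha_0)$,
\[
|B_x-B_{x'}|\le C|x-x'|^\gamma,\qquad|B_x(x'-x)|\le C|x-x'|^{1+\gamma}.
\]
By Whitney's extension theorem, near $x_0$ the set $\cS$ lies in a $C^{1,\gamma}$ graph over $\ker B_{x_0}$.
\end{proof}

\section{On the structure of $3$-uniform measures}

We prove Theorem \ref{C}, beginning with cones.

\begin{lem}\label{cones}
A conical $3$-uniform measure is a rotation of $\HH^3\res C_\xi$, with $\xi$ as in \eqref{latin}.
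\end{lem}

\begin{proof}
Let $S_1,\dots,S_N$ be the spheres of Theorem \ref{known}(iii). Let $S_j$ have center $c_j$ and radius $\rho_j$, and let $\pi_j$ be the projection onto the linear $3$-plane $V_j$ parallel to it.

Fix $i$ and let $x\in S_i$. The map $y\mapsto x\cdot y$ sends area on $\Omega$ to $2\pi\,ds$ on $[-1,1]$. This measure has no atoms, so $\pi_jx\ne0$. By Archimedes' theorem,
\begin{equation}\label{tile}
\sum_j\frac{\rho_j}{|\pi_jx|}\chi_{I_j(x)}=\chi_{[-1,1]}\quad\text{a.e.},
\end{equation}
where $I_j(x)$ has center $x\cdot c_j$ and half-length $\rho_j|\pi_jx|$. In particular $|\pi_jx|\ge\rho_j$.

Call $j$ \emph{moving} if $I_j(x)$ is not constant for $x\in S_i$, and suppose that such indices exist. Their total contribution to \eqref{tile} does not depend on $x$. Hence the largest of their right endpoints is a constant $e$, and the sum of the weights $\rho_j/|\pi_jx|$ of the moving intervals ending at $e$ is constant. The endpoints are analytic in $x$. So for generic $x$ these are the intervals that end at $e$ for all $x$. For each of them, $|\pi_jx|=(e-x\cdot c_j)/\rho_j$ is a positive, nonconstant affine function on $S_i$.

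A sum of reciprocals of such functions cannot be constant. To see this, restrict to a great circle on which one of them is nonconstant. For $a>b>0$, the function $1/(a+b\cos(t-t_0))$ is rational in $e^{it}$, and its pole in the unit disc determines it up to a positive factor. So the poles cannot cancel.

Thus no index is moving, and $\pi_ic_j=0$ for all $i,j$. For unit $u\in V_i$ we get
\[
\rho_j\le|\pi_j(c_i+\rho_iu)|=\rho_i|\pi_ju|.
\]
Hence all radii are equal and all $V_j$ coincide. The total area gives $\rho_j=N^{-1/2}$. With $\xi_j=\sqrt Nc_j$, \eqref{tile} says that the intervals $[\xi_i\cdot\xi_j-1,\xi_i\cdot\xi_j+1]$ tile $[-N,N]$. This is \eqref{latin}.
\end{proof}

From now on $\nu$ is a nonflat $3$-uniform measure with support $\Sigma$, and $\nu_\infty=\HH^3\res C_\xi$ with $N\ge2$. We must show that $\nu$ is a translate of $\nu_\infty$. The fact that the dimension is odd enters through the next lemma.

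\begin{lem}\label{decay}
If a polynomial $P$ is $O(|y|^{-c})$ on $\Sigma$ as $|y|\to\infty$, for some $c>0$, then $P=0$ on $\Sigma$.
\end{lem}

\begin{proof}
For large $k$, $(2\pi t)^{3/2}\langle P^{2k}\rangle_t\to\int P^{2k}d\nu<\infty$. Only integer powers of $t$ occur in Theorem \ref{preiss}(ii), so the limit is zero.
\end{proof}

Put $\lambda_{ij}=\xi_i\cdot\xi_j$. Then $\lambda_{ii}=N-1$, and $\lambda_{ij}=1-N$ forces $\xi_j=-\xi_i$. So the family is symmetric and $N$ is even. Split $\RR^m=\RR^3\times E\times E'$, where $E$ is the span of the $\xi_i$, and write $y'$ for the $E'$ component of $y$.

Fix $i$ and $\omega\in S^2$. For $1\le j\le N$ and $\omega'\in S^2$, put
\[
u=\omega\cdot\omega',\qquad s=(u+\lambda_{ij})/N.
\]
If $(j,\omega')$ is uniformly distributed, then $s$ is uniform on $[-1,1]$. Each $j$ corresponds to an interval, which we call \emph{layer $j$}. The \emph{profile} of a function of $(j,\omega')$ is its conditional mean given $s$, extended by zero to $\RR$. By the Funk--Hecke formula, a spherical harmonic $Y(\omega')$ of degree $l$ has profile $P_l(u)Y(\omega)$, where $P_l$ is the Legendre polynomial.

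\begin{proof}[Proof of Theorem \ref{C}]
\emph{Step 1: the ends of $\Sigma$.} Apply Corollary \ref{smooth} to $\nu_{0,R}$. Outside a compact set, $\Sigma$ consists of $N$ smooth graphs
\[
X_i(v)=\big(v,\ \tau\xi_i+z_i(v),\ \phi_i(v)\big),\qquad v=\tau\omega,\quad\tau\ge\tau_0,
\]
with $|\nabla^k(z_i,\phi_i)|=o(\tau^{1-k})$ for all $k$. We often omit the index. Since $y'=0$ on $C_\xi$, Theorem \ref{preiss}(ii) gives $\langle|y'|^2\rangle_t=O(1)$. Interpolating on dyadic annuli, we get
\begin{equation}\label{phi}
\int_{\tau_0<|v|<R}|\phi|^2\,dv\le CR^3,\qquad|\nabla^k\phi|\le C_k\tau^{1/10-k}.
\end{equation}

To control $z$ we use the polynomials $p_q$. For $b\in E$, the derivative $\partial_bp_q^*(\omega,\xi_i,0)$ is a nonzero multiple of
\[
\int_{-1}^1s^{2q-1}\big(\xi_{j(s)}\cdot b-s\,\xi_i\cdot b\big)\,ds,
\]
where $j(s)$ is the layer containing $s$. The bracket is odd in $s$. If all these integrals vanish, then so does the bracket, and this forces $b=0$.

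So we can apply the implicit function theorem to $\dim E$ of the equations $\tau^{-2q}p_q(X_i)=0$. Locally in $\omega$ it gives
\begin{equation}\label{ift}
z/\tau=Z(\omega,1/\tau,\phi/\tau),
\end{equation}
with $Z$ real analytic and $Z(\omega,0,0)=0$. As $p_q^*$ is even in $y'$, the derivative of $Z$ in its last argument vanishes at $(\omega,0,0)$. Hence
\begin{equation}\label{zexp}
z=z^0(\omega)+\tau^{-1}\Psi(\omega,\phi)+O(\tau^{-3/2}),
\end{equation}
where $z^0$ is smooth and $\Psi$ is, locally in $\omega$, a polynomial of degree at most $2$ in $\phi$.

The area element of $X_i$ is $\sqrt N(1+\eta)\,dv$, where
\begin{equation}\label{eta}
\eta=\tfrac1N\xi_i\cdot\partial_\tau z+\tfrac1{2N}|\partial_\tau\phi|^2+\tfrac12\tau^{-2}|\nabla_\omega\phi|^2+O(|\nabla z|^2+|\nabla\phi|^4).
\end{equation}
By \eqref{phi} and \eqref{ift}, $\eta=O(\tau^{-9/5})$.

Let $X=X_i(R\tau\omega)$ with $1\le\tau\le2$, let $Y=X_j(R\sigma\omega')$, and write $[f]=f(X)-f(Y)$. By uniformity, $\int e^{-|X-Y|^2/2NR^2}d\nu(Y)$ has the same value as the corresponding integral on the cone. Therefore, as $R\to\infty$,
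\begin{gather}
\sum_j\iint e^{-\sigma^2/2+\tau\sigma s}\big\{(1+\eta(Y))e^{-U}-1\big\}\sigma^2d\sigma\,d\omega'=O(R^{-3}),\label{gauss}\\
U=\frac{(\tau\xi_i-\sigma\xi_j)\cdot[z]}{NR}+\frac{|[z]|^2+|[\phi]|^2}{2NR^2},\nonumber
\end{gather}
where $\sigma\ge\tau_0/R$. We examine the terms of order $R^{-1}$ and $R^{-2}$. We shall use that $M_p=\int_0^\infty\sigma^pe^{-\sigma^2/2}d\sigma$ satisfies $M_{p+2}=(p+1)M_p$.

\medskip
\emph{Step 2: $z^0$ comes from a translation.} The term of order $R^{-1}$ gives
\[
\sum_j\iint e^{-\sigma^2/2+\tau\sigma s}(\tau\xi_i-\sigma\xi_j)\cdot[z^0]\,\sigma^2d\sigma\,d\omega'=0.
\]
This equation is linear and commutes with rotations. So we may treat each spherical harmonic degree $l$ of $z^0$ separately. Let $a$ and $b$ be the profiles of $\xi_j\cdot[z^0]$ and $\xi_i\cdot[z^0]$. The coefficient of $\tau^p$ gives $\int(ps^{p-1}b-(p+2)s^pa)\,ds=0$ for all $p\ge0$. That is,
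\begin{equation}\label{ode1}
(sa-b)'=2a\qquad\text{as distributions on }\RR.
\end{equation}
Evaluate all $z^0_j$ at $\omega$, and put $G_j=\xi_j\cdot z_j^0$. On layer $j$ we have $a=\xi_j\cdot z_i^0-G_jP_l(u)$ and $b=G_i-\xi_i\cdot z_j^0P_l(u)$. There \eqref{ode1} reads
\[
\xi_j\cdot z_i^0+G_j(uP_l'-P_l)+(\lambda_{ij}G_j-N\xi_i\cdot z_j^0)P_l'=0.
\]

If $l\ge2$, the coefficients of $u^l$ and $u^{l-1}$ give $G_j=0$ and $\xi_i\cdot z_j^0=0$. So this component vanishes.

If $l=0$, then $\xi_j\cdot z_i^0=G_j$ for all $i,j$. So $z_i^0$ does not depend on $i$.

If $l=1$, the equations for $(i,j)$ and $(j,i)$ give
\[
\xi_j\cdot z_i^0=\lambda_{ij}\frac{G_j+NG_i}{N^2-1}.
\]
Substituting, we find that at both ends of layer $j$
\[
sa-b=\frac N{N^2-1}(s^2-1)(G_j+NG_i).
\]
By \eqref{ode1}, $sa-b$ is continuous. So all $G_j$ equal one linear function $G(\omega)$, and $z_i^0=G(\omega)\xi_i/(N-1)$.

The components with $l=0$ and $l=1$ are thus produced by translations in $E$ and in $\RR^3$. We translate $\Sigma$ so that $z^0=0$, and apply Step 1 to the translate.

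\medskip
\emph{Step 3: $\phi$ is constant.} Put $f=|v|z$. By \eqref{ift} and \eqref{eta}, we have $|f|\le C(1+|\phi|^2)$ and
\begin{equation}\label{coerc}
c|\nabla\phi|^2-C\frac{1+|\phi|^2}{|v|^2}\le\eta\le C|\nabla\phi|^2+C\frac{1+|\phi|^2}{|v|^2}.
\end{equation}
Multiplying \eqref{gauss} by $NR^2$ gives, uniformly in $X$,
\begin{multline}\label{ord2}
\sum_j\iint e^{-\sigma^2/2+\tau\sigma s}\Big\{NR^2\eta(Y)-\tfrac12|[\phi]|^2\\
-(\tau\xi_i-\sigma\xi_j)\cdot\Big(\frac{f(X)}\tau-\frac{f(Y)}\sigma\Big)\Big\}\sigma^2d\sigma\,d\omega'=o(1).
\end{multline}
By \eqref{phi} we can choose $X$ with $|\phi(X)|\le C$. Then \eqref{phi}, \eqref{coerc} and \eqref{ord2} yield
\[
\int_{\tau_0<|v|<R}(|\nabla\phi|^2+|\eta|)\,dv\le CR.
\]
So every sequence $R\to\infty$ has a subsequence along which
\[
\phi(R\,\cdot)\to\phi^0\ \text{ in }L^2_{\rm loc},\qquad f(R\,\cdot)\to f^0=\Psi(\omega,\phi^0)\ \text{ in }L^1_{\rm loc},
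\]
and $NR^2\eta(Rv)\,dv$ tends to a signed measure $h$ on each sheet. Our bounds allow passage to the limit in \eqref{ord2}, including near $\sigma=0$ and $\sigma=\infty$.

These limits are homogeneous. Indeed, for a polynomial $P$ on $\RR^3\times E$, consider
\[
R\int y'Pe^{-|y|^2/2}d\nu_{0,R}\qquad\text{and}\qquad R^2\int Pe^{-|y|^2/2}d(\nu_{0,R}-\nu_\infty).
\]
Along the subsequence, the first tends to a Gaussian moment of $\phi^0$. The second tends to a fixed multiple of a Gaussian moment of $h$, plus terms determined by $\phi^0$ and $f^0$. By Theorem \ref{preiss}(ii) both have expansions in powers of $R$, so they converge as $R\to\infty$. Gaussian moments determine measures of polynomial growth. Hence $\phi^0$ and $h$ do not depend on the sequence, and so they are invariant under rescaling. Thus $\phi_j^0$ and $f_j^0$ depend only on the angle, and $h=d\sigma\otimes h_j(d\omega')$ on sheet $j$.

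Average the limit of \eqref{ord2} over $\omega\in S^2$, and denote spherical means by a bar. Put $m_{ij}=\xi_i\cdot\overline{f_j^0}$. If $\phi_i^{(l)}$ is the component of degree $l$ of $\phi_i^0$, put
\[
g_{ij}(u)=\sum_l\overline{\phi_i^{(l)}\cdot\phi_j^{(l)}}\,P_l(u).
\]
This function is continuous on $[-1,1]$. On layer $j$, define $a=m_{ji}$, $b=m_{ij}$, $k=\overline{h_j}$ and
\[
e=m_{ii}+m_{jj}+\tfrac12\overline{|\phi_i^0|^2}+\tfrac12\overline{|\phi_j^0|^2}-g_{ij}(u).
\]
The coefficient of $\tau^p$ gives
\begin{equation}\label{mom2}
\int_{-1}^1\big(ks^p+(p+3)as^{p+1}+pbs^{p-1}-(p+1)es^p\big)\,ds=0\qquad(p\ge0).
\end{equation}
Equivalently, $k+3sa-(s^2a)'-b'+se'=0$ as distributions. Inside layer $j$ this reads
\[
Ng_{ij}'(u)=m_{ji}+\overline{h_j}/s.
\]

For each $j$ there is an $i$ with $\lambda_{ij}=1$, and then layer $j$ has $s=0$ as an endpoint. As $g_{ij}$ is bounded, $\overline{h_j}=0$. So every $g_{ij}$ is affine, and
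\[
m_{ji}=N\ell_{ij},\qquad\text{where }\ell_{ij}=\overline{\phi_i^{(1)}\cdot\phi_j^{(1)}}.
\]
Let $\ell=\avg_i\ell_{ii}\ge0$, and let $V$ be the variance of $\phi^0$ over all sheets and angles. Averaging \eqref{mom2} with $p=0$ over $i$, we get
\[
V+2N\ell=3\avg_{i,j}\lambda_{ij}\ell_{ij}\le3\avg_{i,j}|\lambda_{ij}|\frac{\ell_{ii}+\ell_{jj}}2=\frac{3N}2\ell.
\]
The last equality uses \eqref{latin} and the fact that $N$ is even. Hence $V=0$.

After a translation in $E'$ we have $\phi^0=0$. Then $\langle|y'|^2\rangle_t\to0$, so this quantity is $O(1/t)$ by Theorem \ref{preiss}(ii). Interpolation gives $\phi=O(\tau^{-1/2})$, and Lemma \ref{decay} gives $\phi=0$.

\medskip
\emph{Step 4: $z=0$.} By \eqref{ift}, $z=\sum_{k\ge1}z^k(\omega)\tau^{-k}$ is now a convergent series. Suppose that $z\ne0$, and let $k$ be the least index with $z^k\ne0$ on some sheet.

Let $A$ be the second fundamental form of $\Sigma$ and $H$ its trace. The volume of a small ball is
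\[
\omega_3r^3\Big(1+\frac{2|A|^2-|H|^2}{40}r^2+o(r^2)\Big)
\]
by \cite{KaP}. So $2|A|^2=|H|^2$, as in \cite{KoP}. Let $e_1,e_2,e_3$ be an orthonormal tangent frame with $e_1$ along $\partial_\tau X$, and put $T=A_{22}+A_{33}$. The identity becomes
\begin{equation}\label{ric}
2\,T\cdot A_{11}=|A_{11}|^2+|A_{22}-A_{33}|^2+4\big(|A_{12}|^2+|A_{13}|^2+|A_{23}|^2\big).
\end{equation}
Each square on the right vanishes on the cone, so the right side is $O(\tau^{-2k-4})$. The left side is $c\,\xi_i\cdot z^k\tau^{-k-3}+O(\tau^{-k-4})$ with $c>0$. Hence $\xi_i\cdot z^k=0$ on every sheet.

Write points of $\Sigma$ as $(v,\zeta)\in\RR^3\times\RR^{m-3}$. The polynomial $|\zeta|^2-(N-1)|v|^2$ equals $2\tau\xi_i\cdot z+|z|^2=O(\tau^{-k})$ on the sheets. By Lemma \ref{decay} it vanishes on $\Sigma$. So $\mathbf n=((N-1)v,-\zeta)$ is normal to $\Sigma$, and $|\mathbf n|^2=N(N-1)\tau^2$. For a unit tangent vector $e$ with $\RR^3$ component $e_v$,
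\[
A(e,e)\cdot\mathbf n=1-N|e_v|^2.
\]
Since $|\partial_\tau X|^2\ge1+(\partial_\tau|\zeta|)^2=N$, we have $A_{11}\cdot\mathbf n\ge0$. As $\tau\to\infty$, $A_{11}\cdot\mathbf n\to0$ and $T\cdot\mathbf n\to-2(N-1)$. Let a prime denote the part orthogonal to $\mathbf n$. By \eqref{ric}, $T'\cdot A_{11}'\ge0$ for large $\tau$.

The space of normal vectors orthogonal to $\mathbf n$ tends to $\{0\}\times\xi_i^\perp$. For a fixed vector $b$ in the latter space,
\[
b\cdot A'=\nabla_\Sigma^2(b\cdot z)+(b\cdot z)\frac{A\cdot\mathbf n}{|\mathbf n|^2}.
\]
The metric of the sheet is asymptotic to $Nd\tau^2+\tau^2d\omega^2$. Therefore
\[
N\tau^{k+2}A_{11}'\to k(k+1)z^k,\qquad N\tau^{k+2}T'\to(N\Delta_{S^2}-2k-2)z^k.
\]
Thus $z^k\cdot(N\Delta_{S^2}-2k-2)z^k\ge0$ on $S^2$. Integration gives $z^k=0$ on every sheet, a contradiction.

So $\nu-\nu_\infty$ has compact support. For any polynomial $P$, the values of $\langle P\rangle_t$ for the two measures then differ by $(2\pi t)^{-3/2}\big(\int P\,d(\nu-\nu_\infty)+o(1)\big)$. By Theorem \ref{preiss}(ii), all moments of $\nu-\nu_\infty$ vanish. Hence $\nu=\nu_\infty$.
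\end{proof}

\end{document}
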